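# The even filtration on the K-theory of fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the motivic filtration on the integral K-theory spectrum of a global field is the even filtration. In particular, the motivic cohomology of such a field is a functor of its K-theory ring spectrum. The same comparison holds $\ell$-adically for every field that contains a primitive $\ell$-th root of unity and has finitely many $\ell$-th power classes. For an arbitrary field we determine the obstructions to the comparison: they are the Beilinson–Soulé conjecture and the integral $K(\pi,1)$-conjecture for Tate motives.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Conventions. 4. Weighted ring spectra. 5. Koszul algebras and bar constructions. 6. Examples.

## 1. Introduction

Hahn, Raksit and Wilson [HRW] attached to every commutative ring spectrum an *even filtration*. It recovers the Adams–Novikov filtration on the sphere and the Bhatt–Morrow–Scholze filtration on topological Hochschild homology. Pstrągowski [Ps1] gave a version that needs only an associative multiplication. The oldest motivic filtration, the one on the K-theory of a field $F$, is constructed from algebraic cycles. This leads to the question whether it, too, is the even filtration.

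An $\ell$-adic comparison for local and global fields has been announced by Burklund and Krause. In [Ps2] Pstrągowski remarks that the $\ell$-adic question is closely related to the Koszulity of Galois cohomology, and announces work on this relation. Neither announcement is used below.

We answer the question for the uncompleted spectrum $K(F)$ when $F$ is a global field or an algebraic extension of one. Theorem 6.5 gives an equivalence
$$\mathrm{fil}^\bullet_{ev}K(F)\simeq \mathrm{Fil}^\bullet_{mot}K(F),\qquad\text{hence}\qquad \mathrm{gr}^n_{ev}K(F)\simeq \mathbf Z(n)(F)[2n],$$
for both versions of the even filtration. No prime is inverted, and real places are allowed. Theorem 6.7 proves the $\ell$-adic statement whenever $F$ contains a primitive $\ell$-th root of unity and $F^\times/\ell$ is finite. Such fields can have arbitrary cohomological dimension. Here the input is the Elementary Type Conjecture, proved in [Ps2].

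Our approach uses the graded ring $\bigoplus_n\mathbf Z(n)(F)[2n]$ of motivic cochains, whose modules are Tate motives by Spitzweck's representation theorem [Sp]. Under the Beilinson–Soulé conjecture, perfect even $K(F)$-modules lift uniquely to filtered modules, and this produces a comparison map. Theorem 4.5 shows that the map is an equivalence exactly when the bar construction of the motivic cochains is connective. This condition is an integral form of the $K(\pi,1)$-conjecture [BK], [KM]. Its relation to the effaceability of higher extensions goes back to Beilinson and is studied in [Po1].

For global fields we verify the condition by class field theory. The argument is related to Positselski's proof that their Milnor rings modulo $\ell$ are Koszul [Po2], and to the mild pro-$\ell$ groups of Labute [La] and Schmidt [Sc]. Koszulity of the Milnor ring is not enough for us. We need all Tate twists, and we must exclude divisible torsion in the bar construction.

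We do not prove the comparison for all fields. By Corollary 6.1 and Remark 6.2, that would prove both the Beilinson–Soulé conjecture and Positselski's Koszulity conjecture.

Sections 2 and 3 collect the results and notation we use. Section 4 proves the comparison theorem for abstract filtered rings. Section 5 contains the algebra needed to check its hypothesis, and Section 6 treats K-theory.

## 2. Preliminaries

Let $R$ be a ring spectrum. The category $\mathrm{Perf}(R)_{ev}$ of *perfect even* modules is the closure of the modules $\Sigma^{2k}R$, $k\in\mathbf Z$, under extensions and retracts. Its coverings are the maps with perfect even fibre. We use the following facts from [Ps1].

**(a)** An additive presheaf of spectra on $\mathrm{Perf}(R)_{ev}$ is a sheaf if and only if it takes cofibre sequences of perfect even modules to fibre sequences.

**(b)** Additive sheaves have a t-structure. The connective objects are those whose negative homotopy sheaves vanish, and the coconnective objects are those with coconnective sections. With $Y=\mathrm{map}_R(-,R)$, the even filtration is
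$$\mathrm{fil}^q_{ev}R=(\tau_{\ge 2q}Y)(R).$$
It is functorial for maps of $E_1$-rings.

**(c)** A module is *even flat* if it is a filtered colimit of perfect even modules. Even flat modules are closed under extensions and filtered colimits. Suppose that $R\to C$ is a map of $E_\infty$-rings with even flat cofibre and that $\pi_*C$ is even. Then the filtration of [HRW] is the completion of $\mathrm{fil}^\bullet_{ev}R$, and it equals $\mathrm{Tot}\,\tau_{\ge2\bullet}(C^{\otimes_R\,*+1})$.

Let $O$ be a field or a Dedekind domain. The slice filtration of $\mathsf{KGL}$ gives a filtered $E_\infty$-ring $\mathrm{Fil}^\bullet_{mot}K(O)$, natural in $O$ [GRSØ]. Its graded pieces are $\mathbf Z(n)(O)[2n]$, with the usual product on cohomology ([Le] for fields, [Ba] for Dedekind domains). For a field, $\mathrm{Fil}^n_{mot}$ is $n$-connective, and it equals $K(F)$ for $n\le0$.

We need the following facts about motivic cohomology, which commutes with filtered colimits of the rings considered.

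**(d)** If $\ell$ is invertible in $O$, then $H^i(O,\mathbf Z/\ell(n))=H^i_{et}(O,\mu_\ell^{\otimes n})$ for $i\le n$. For a field, motivic cohomology vanishes for $i>n$. For Dedekind domains there are localization sequences. See [Vo], [Ge].

**(e)** If $F$ has characteristic $p$, then $\mathbf Z/p(n)(F)=K^M_n(F)/p\,[-n]$ [GL].

**(f)** Let $F$ be a global field. Then $H^i(F,\mathbf Q(n))=0$ for $n\ge1$ and $i\ne1$. If $S$ is a finite nonempty set of places and $\ell$ is invertible in $O_S$, then $H^i(O_S,\mathbf Z_{(\ell)}(n))$ is finite for $i,n\ge2$. Moreover $\mathbf Z(n)(\mathbf F_q)=\mathbf Z/(q^n-1)[-1]$ for $n\ge1$. These results rest on the work of Borel, Harder, Quillen and Soulé; see [Ka].

For class field theory and the cohomology of rings of $S$-integers we refer to [NSW].

## 3. Conventions

Categories are $\infty$-categories, tensor products are derived, and $\mathrm{map}$ denotes a mapping spectrum. We write $H^i=\pi_{-i}$, so a complex is connective if $H^i=0$ for $i>0$.

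Filtrations are decreasing. The underlying spectrum of a filtered spectrum $X$ is $|X|=\operatorname{colim}_n X^{-n}$. The twist $X(k)$ is given by
$$X(k)^n=\Sigma^{2k}X^{n-k}.$$

A connected graded algebra $D$ over $\mathbf F_\ell$ is *Koszul* if $\mathrm{Tor}^D_{s,t}(\mathbf F_\ell,\mathbf F_\ell)=0$ for $s\ne t$.

## 4. Weighted ring spectra

**Definition 4.1.** A *weighted ring* is a filtered $E_\infty$-ring $R^\bullet$ such that $R^n=R$ for $n\le0$, the spectrum $R^n$ is $n$-connective for $n\ge0$, and $\Lambda=\mathrm{gr}^0R$ is a discrete principal ideal domain.

We put
$$A_n=\Sigma^{-2n}\mathrm{gr}^nR,\qquad B_n=\Sigma^{-2n}(\Lambda\otimes_{\mathrm{gr}R}\Lambda)_n .$$
The bar construction $B_n$ has a finite filtration with quotients
$$A_{n_1}[1]\otimes_\Lambda\dots\otimes_\Lambda A_{n_s}[1],\qquad n_i\ge1,\quad \textstyle\sum n_i=n. \tag{1}$$
We consider two conditions.

* **(V)** $H^i(A_n)=0$ for all $n$ and all $i<0$.
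* **(K)** $H^i(B_n)=0$ for all $n$ and all $i>0$.

Let $\mathcal C$ be the category of filtered $R^\bullet$-modules, and put $P(k)=R^\bullet(k)$. These objects are compact, and
$$\mathrm{map}(P(k),X)=\Sigma^{-2k}X^k. \tag{2}$$
Let $\mathcal E\subset\mathcal C$ be their closure under extensions and retracts. A map in $\mathcal E$ is a *covering* if its fibre lies in $\mathcal E$.

For $X\in\mathcal C$ put
$$\omega_kX=\Sigma^{-2k}(\Lambda\otimes_{\mathrm{gr}R}\mathrm{gr}X)_k .$$
For $M\in\mathcal E$ each $\omega_kM$ is a projective $\Lambda$-module in degree $0$. Hence $\omega_k$ takes coverings to split surjections.

**Lemma 4.2.** *Assume* (V). *Then $M\mapsto|M|$ is an equivalence $\mathcal E\to\mathrm{Perf}(R)_{ev}$ which identifies the coverings.*

*Proof.* By (2), the cofibre of
$$\mathrm{map}(P(k),P(j))\to\mathrm{map}_R(\Sigma^{2k}R,\Sigma^{2j}R)$$
is $\Sigma^{-2m}R/R^m$, where $m=k-j$. It has a finite filtration with quotients $\Sigma^{2n-2m}A_n$, $0\le n<m$. By (V) it is $(-2)$-truncated. Passing to extensions and retracts, we see that
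$$\mathrm{map}(M,N)\to\mathrm{map}_R(|M|,|N|) \tag{3}$$
has $(-2)$-truncated cofibre for all $M,N\in\mathcal E$. So (3) is bijective on $\pi_i$ for $i\ge-1$.

The functor is therefore fully faithful, and its image is closed under extensions. The image is closed under retracts because $\mathcal E$ is idempotent complete. Thus the functor is an equivalence, and it preserves coverings.

Conversely, suppose that $|M'|\to|M|$ has fibre $|N|$ with $N\in\mathcal E$. The boundary map lifts to $M\to\Sigma N$. The fibre of the lift lies in $\mathcal E$, and by full faithfulness it is equivalent to $M'$ over $M$. So $M'\to M$ is a covering. ∎

Assume (V). By (a) and the lemma, the formula
$$Y^q(M)=\mathrm{map}(M,R^{\bullet+q})=\Sigma^{2q}\mathrm{map}(M,P(-q))$$
defines a tower of additive sheaves mapping to $Y$, with $Y^q(P(0))=R^q$. By (3) we have $\tau_{\ge2q}Y^q\simeq\tau_{\ge2q}Y$. Evaluating $\tau_{\ge2q}Y^q\to Y^q$ on $P(0)$ gives the *comparison map*
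$$c\colon\mathrm{fil}^\bullet_{ev}R\to R^\bullet .$$

**Lemma 4.3.** *If $\mathrm{fil}^\bullet_{ev}R$ and $R^\bullet$ are equivalent as filtered spectra, then* (V) *holds. Given* (V), *the map $c$ is an equivalence if and only if the following holds.*

* **(E)** *Every map $M\to\Sigma^iP(j)$ with $M\in\mathcal E$ and $i>0$ vanishes on some covering of $M$.*

*Proof.* A map from a perfect even module to an odd suspension of $R$ vanishes on its own fibre, and this fibre is a covering. So the odd homotopy sheaves of $Y$ vanish. By (b), $\mathrm{gr}^q_{ev}R$ is $2q$-truncated. This proves the first assertion.

Condition (E) says that all the sheaves $Z^q=\tau_{<2q}Y^q$ vanish. The map $c$ is an equivalence if and only if $Z^q(P(0))=0$ for all $q$. Twisting is an automorphism of the site, and
$$Z^q(P(k))=\Sigma^{-2k}Z^{q+k}(P(0)).$$
By (a), an additive sheaf that vanishes on all the $P(k)$ is zero. So the two conditions agree. ∎

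**Lemma 4.4.** *Let $X\in\mathcal C$. Suppose that all $X^n$ are connective and that their connectivity tends to infinity with $n$. Suppose also that $\omega_kX$ is connective for all $k$ and zero for $k<a$. Then $X$ is built by sums, extensions and a sequential colimit from the objects $\Sigma^iP(k)$ with $i\ge0$ and $k\ge a$.*

*Proof.* Suppose that all $X^n$ are $d$-connective. The positive weight part of $\mathrm{gr}R$ is $1$-connective, so
$$\pi_{d-2k}\,\omega_kX=\operatorname{coker}(\pi_dX^{k+1}\to\pi_dX^k).$$
This group vanishes unless $a\le k\le d/2$. Also $\pi_dX^n=0$ for large $n$. Hence there is a map to $X$ from a sum of objects $\Sigma^{d-2k}P(k)$, with $a\le k\le d/2$, which is onto on $\pi_d$ in every filtration degree.

Its cofibre satisfies the hypotheses of the lemma and is $(d+1)$-connective. Repeat the construction. The colimit of the successive cofibres is zero, which proves the claim. ∎

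**Theorem 4.5.** *For every weighted ring,* (E) *and* (K) *are equivalent. Consequently, under* (V), *the map $c$ is an equivalence if and only if* (K) *holds.*

*Proof.* Assume (K). Let $\mathcal E_{\le0}$ be the closure of the $P(k)$, $k\le0$, under extensions and retracts. Call $X\in\mathcal C$ *locally connective* if every map $M\to\Sigma^iX$, with $M\in\mathcal E_{\le0}$ and $i>0$, vanishes on a covering whose fibre lies in $\mathcal E_{\le0}$. Such objects are closed under suspensions and extensions. By compactness they are closed under sums and sequential colimits.

Every object of $\mathcal E$ has a twist in $\mathcal E_{\le0}$. So (E) follows once we know that all $P(j)$ are locally connective. For $j\ge0$, formula (2) shows that $\mathrm{map}(M,P(j))$ is already connective. For $j<0$ we use descending induction.

Let $I=\pi_0R^\bullet$, so that $I^n=\Lambda$ for $n\le0$ and $I^n=0$ for $n>0$. Then $\omega_kI=B_k$. Let $X$ be the cofibre of $P(0)\to I$. By (K), Lemma 4.4 applies to $X$ with $a=1$. By induction, $X(j)$ is locally connective.

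Now consider a map $M\to\Sigma^iP(j)$. If $i=1$, its fibre is the required covering. Let $i\ge2$. By (2), the spectrum $\mathrm{map}(M,I(j))$ is connective. So the map lifts to $M\to\Sigma^{i-1}X(j)$, and this lift vanishes on a covering of the required kind. This proves (E).

Conversely assume (E). We now use the term locally connective with $\mathcal E$ in place of $\mathcal E_{\le0}$. Regard graded $\mathrm{gr}R$-modules as filtered modules with zero transition maps; this functor is right adjoint to $\mathrm{gr}$. The object $\mathrm{gr}P(k)$ is locally connective, being the cofibre of $\Sigma^2P(k-1)\to P(k)$. By (2), so is $\Lambda$, placed in weight $0$.

Define graded modules $T_m$, concentrated in weights $\ge m$, by
$$T_0=\Lambda,\qquad T_{m+1}=\operatorname{cofib}\big(\mathrm{gr}R\otimes_\Lambda(T_m)_m\to T_m\big).$$
Then $\Lambda\otimes_{\mathrm{gr}R}T_m$ is the part of $\Lambda\otimes_{\mathrm{gr}R}\Lambda$ of weights $\ge m$. In particular $(T_m)_m=\Sigma^{2m}B_m$.

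Suppose that $B_k$ is connective for all $k<m$. Then $T_m$ is locally connective. A class $y\in H^i(B_m)$ with $i>0$ defines a map $P(m)\to\Sigma^iT_m$, which vanishes on some covering $M\to P(m)$. Take the adjoint graded maps and apply $\Lambda\otimes_{\mathrm{gr}R}-$. In weight $m$ we find that
$$\omega_mM\to\Lambda\xrightarrow{\;y\;}\Sigma^iB_m$$
is null. The first map is a split surjection, so $y=0$. Induction on $m$ gives (K).

The last assertion follows from Lemma 4.3. ∎

The next statement lets us pass to the filtration of [HRW].

**Proposition 4.6.** *Let $X\in\mathcal C$ satisfy the hypotheses of Lemma 4.4. If every $\omega_kX$ is a flat $\Lambda$-module in degree $0$, then $|X|$ is even flat.*

*Proof.* By Lemma 4.4, all $X^n$ are $2a$-connective and $\pi_{2a}X^{a+1}=0$. Hence $\pi_{2a}X^a=\omega_aX$. Choose a free resolution $0\to L_1\to L_0\to\omega_aX\to0$. Since $\pi_0\mathrm{map}(P(a),P(a))=\Lambda$, we can realize $L_1\to L_0$ by a map between sums of copies of $P(a)$. Let $N$ be its cofibre.

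There is a map $N\to X$ inducing an isomorphism on $\omega_a$. The $R$-module $\Sigma^{-2a}|N|$ has homotopy groups $\pi_*R\otimes_\Lambda\omega_aX$, so it is flat. By Lazard's theorem [Lu, 7.2.2.15], $|N|$ is even flat.

The cofibre of $N\to X$ satisfies the same hypotheses with $a+1$ in place of $a$. Iterating, we write $|X|$ as a sequential colimit of extensions of even flat modules. ∎

## 5. Koszul algebras and bar constructions

In this section $A_n$ and $B_n$ are formed from the motivic cochains of a field or a Dedekind domain $O$. We fix a prime $\ell$ which is invertible in $O$ and put
$$H=\bigoplus_{i,n}H^i(O,\mathbf Z/\ell(n)).$$
We assume that $H^i(O,\mathbf Z/\ell(n))=0$ for $i>n$. This is automatic for a field.

Let $e$ be the order of the mod $\ell$ cyclotomic character, and let $\tau$ generate $H^0(O,\mu_\ell^{\otimes e})$. By (d), $H$ is free over $\mathbf F_\ell[\tau]$. Grade the quotient $D=H/\tau$ by cohomological degree. Then
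$$D^0=\mathbf F_\ell,\qquad D^i=\bigoplus_{i\le n<i+e}H^i_{et}(O,\mu_\ell^{\otimes n}). \tag{4}$$

**Lemma 5.1.** *If $D$ is Koszul, then every $B_n/\ell$ is connective. If in addition each $H^i(A_n)_{(\ell)}$ with $i\ge2$ has finite exponent, then every $(B_n)_{(\ell)}$ is connective.*

*Proof.* The filtration (1) gives a spectral sequence
$$\mathrm{Tor}^H_{s,t}(\mathbf F_\ell,\mathbf F_\ell)\Rightarrow H^{t-s}(B/\ell), \tag{5}$$
where $t$ is the cohomological degree. The $\tau$-adic filtration of $H$ is finite in each weight and has associated graded $D[\tau]$. So the left side is a subquotient of
$$\mathrm{Tor}^D(\mathbf F_\ell,\mathbf F_\ell)\otimes E(\sigma\tau),$$
where $E$ denotes an exterior algebra and $\sigma\tau$ has $(s,t)=(1,0)$. This vanishes for $t>s$, which proves the first assertion.

Localize at $\ell$. Under the second hypothesis, each $A_n[1]$ is connective up to a complex killed by a power of $\ell$. Tensor products inherit this property. By (1), $H^i(B_n)$ has finite exponent for $i>0$. But $H^i(B_n)/\ell$ embeds in $H^i(B_n/\ell)=0$. Hence $H^i(B_n)=0$. ∎

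The following variant of the criterion of [La] and [Sc] allows for real places.

**Lemma 5.2.** *Let $D$ be a connected graded-commutative $\mathbf F_\ell$-algebra with*
$$D^1=Q\oplus W\oplus\langle\varepsilon_1,\dots,\varepsilon_r\rangle.$$
*Let $\rho\colon D\to\prod_{i=1}^r\mathbf F_\ell[t_i]$ be a map of graded algebras with $\rho(\varepsilon_i)=t_i$ and $\rho(Q\oplus W)=0$. Suppose that $Q\cdot Q=0$, that the kernel of $\rho$ in degree $2$ is $Q\cdot W$, and that $\rho$ is injective in degrees $\ge3$. Then $D$ is Koszul.*

*Proof.* The algebra is generated by $D^1$. Filter it multiplicatively by giving $Q$, $W$ and the $\varepsilon_i$ the filtration degrees $0$, $1$ and $2$. It suffices to show that the associated graded algebra is Koszul.

The space $J=Q\cdot W$ has filtration degree $1$. Applying $\rho$ shows that $\varepsilon_i^n$ has filtration degree exactly $2n$. The products $W\cdot W$, $Q\varepsilon_i$, $W\varepsilon_i$ and $\varepsilon_i\varepsilon_j$ for $i\ne j$ lie in $J$, so they vanish in the associated graded algebra. That algebra is therefore the fibre product over $\mathbf F_\ell$ of the algebras $\mathbf F_\ell[t_i]$ and of
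$$D'=\mathbf F_\ell\oplus(Q\oplus W)\oplus J,\qquad Q\cdot Q=W\cdot W=0.$$

Fibre products of Koszul algebras are Koszul [PP], so it remains to treat $D'$. By passing to a filtered union we may assume that $Q$ and $W$ are finite dimensional. Order a basis so that $W$ precedes $Q$. Every quadratic monomial that is not a combination of lexicographically smaller ones has the form $wq$. No two such monomials overlap. Hence $D'$ is quadratic and has a Poincaré–Birkhoff–Witt basis, so it is Koszul [PP]. ∎

## 6. Examples

For a field $F$, the filtered ring $\mathrm{Fil}^\bullet_{mot}K(F)$ is a weighted ring with $\Lambda=\mathbf Z$ and $A_n=\mathbf Z(n)(F)$. Condition (V) is the Beilinson–Soulé conjecture for $F$. Condition (K) is what we call the integral $K(\pi,1)$-conjecture.

**Corollary 6.1.** *The even and motivic filtrations on $K(F)$ can be equivalent only if $F$ satisfies the Beilinson–Soulé conjecture. If it does, then $c$ is an equivalence if and only if $F$ satisfies the integral $K(\pi,1)$-conjecture.*

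*Proof.* Combine Lemma 4.3 and Theorem 4.5. ∎

**Remark 6.2.** If $F$ contains a primitive $\ell$-th root of unity, then (K) implies that $D=K^M_*(F)/\ell$ is Koszul; compare [Po1, §9]. Indeed, in this case $H=D[\tau]$. Take a nonzero class in $\mathrm{Tor}^D_{s,n}$ with $s<n$ and $n$ minimal. It is not hit in (5), because $t$ never exceeds the weight. Its only possible nonzero differential lands in $\sigma\tau\cdot\mathrm{Tor}^D_{s-3,n-1}$, which is zero by minimality. So the class survives to $H^{n-s}(B_n/\ell)$, contradicting (K).

### 6.1. Global fields

Let $F$ be a global field and $\ell\neq\operatorname{char}F$ a prime. Put $F'=F(\mu_\ell)$, so that $e=[F':F]$. The groups $H^2(F,\mathbf Z_{(\ell)}(n))$, $n\ge 2$, have infinite exponent, so the second part of Lemma 5.1 does not apply to $F$. We exhaust $F$ by subrings to which it does apply.

Let $F_2$ be the layer of degree $\ell^2$ in the cyclotomic $\mathbf Z_\ell$-extension of $F$. Call a finite place $v\nmid\ell$ *good* if it does not split completely in $F_2$. Let $S$ be a finite nonempty set of places containing the archimedean places and those over $\ell$. Let $\Sigma$ be the union of $S$ and all good places, and let $O$ be the ring of $\Sigma$-integers. As $S$ grows, these rings exhaust $F$.

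**Lemma 6.3.**

1. *If $L/F$ is finite separable and does not contain $F_2$, then the integral closure $O_L$ of $O$ has trivial narrow class group.*
2. *The groups $H^i(O,\mathbf Z_{(\ell)}(n))$ with $i\ge2$ have finite exponent.*
3. *$H^i(O,\mathbf Z/\ell(n))=0$ for $i>n$.*

*Proof.* (1) The narrow class group is the Galois group of a finite abelian extension $L'/L$ in which all finite places over $\Sigma$ split completely. Suppose $L'\ne L$. A group is not the union of two proper subgroups, so some element of $\mathrm{Gal}(L'F_2/L)$ is nontrivial on both $L'$ and $LF_2$. By Chebotarev's theorem it is the Frobenius of a place not over $S$. This place lies over a good place and does not split completely in $L'$, a contradiction.

(2) For $n\le1$ this follows from (1). Let $n\ge2$. The Frobenius of $v$ in the cyclotomic extension is given by the order $Nv$ of the residue field. For good $v$, the $\ell$-adic valuation of $\log Nv$ is therefore bounded independently of $v$. The same then holds for the valuation of $Nv^{n-1}-1$. Now use (f) and the exact sequence
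$$H^i(O_S,\mathbf Z(n))\to H^i(O,\mathbf Z(n))\to\bigoplus_{v\in\Sigma\setminus S}H^{i-1}(k_v,\mathbf Z(n-1)).$$

(3) By localization only $i=n+1$ can contribute. That group is the cokernel of
$$K^M_n(F)/\ell\to\bigoplus_{v\notin\Sigma}K^M_{n-1}(k_v)/\ell.$$
For $n=1$ it is $\mathrm{Pic}(O)/\ell=0$. For $n=2$ it is $SK_1(O)/\ell$, which vanishes by the theorem of Bass, Milnor and Serre. For $n\ge3$ the target is zero. ∎

**Proposition 6.4.** *The algebra $D$ associated with $O$ is Koszul.*

*Proof.* Put $O'=O_{F'}$. By Lemma 6.3(1), and since $e$ is prime to $\ell$, we have $H^1(O,\mu_\ell)=O^\times/\ell$, and each $H^2(O,\mu_\ell^{\otimes n})$ embeds in $\mathrm{Br}(O')[\ell]$. Thus a class of degree $2$ is determined by its localizations, and these vanish outside $\Sigma$.

*An isotropic subspace.* Enumerate the finite places of $\Sigma$ as $v_1,v_2,\dots$. We construct $y_1,y_2,\ldots\in O^\times/\ell$ such that

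* $y_j\cup y_k=0$ for all $j$ and $k$;
* $y_k$ is nontrivial at $v_1,\dots,v_k$ and trivial at the archimedean places.

Suppose $y_1,\dots,y_{k-1}$ are given. Choose a finite set $T\subset\Sigma$ containing $S$, the places $v_1,\dots,v_k$, and all places at which an earlier $y_j$ has valuation prime to $\ell$.

For each finite $v\in T$, choose a nontrivial class $u_v\in F_v^\times/\ell$ whose cup products with itself and with the earlier $y_j$ vanish. If some $y_j$ is nontrivial at $v$, take its class. Otherwise, if $\mu_\ell\subset F_v$, take a Kummer generator of the unramified extension of degree $\ell$. In the remaining case $H^2(F_v,\mu_\ell^{\otimes2})=0$, and we take a uniformizer. Let $u$ be an idèle with these components and with component $1$ elsewhere.

The subgroup
$$U=F^\times\cdot(\mathbf A_F^\times)^\ell\cdot\prod_{v\notin T}O_v^\times$$
corresponds to a finite abelian extension $M/F$ of exponent dividing $\ell$. The field $F_2$ is not contained in $M$, and $[F':F]$ is prime to $\ell$. By Chebotarev's theorem there is a good place $q\notin T$, with uniformizer $\pi_q$, such that $u\pi_q\in U$. If $e>1$ we may also require $\mu_\ell\not\subset F_q$.

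We obtain $y_k\in F^\times$ with the following properties. It has class $u_v$ at each finite $v\in T$ and trivial class at the archimedean places. Its valuation is divisible by $\ell$ outside $T\cup\{q\}$. As $\mathrm{Pic}(O)=0$, its class lies in $O^\times/\ell$.

For $j\le k$, the product $y_j\cup y_k$ vanishes at the places of $T$ by construction. Outside $T\cup\{q\}$ it vanishes because both factors are unramified. At $q$ it vanishes by reciprocity if $e=1$, and because $H^2(F_q,\mu_\ell^{\otimes2})=0$ if $e>1$. So $y_j\cup y_k=0$. Let $Q$ be the span of all the $y_k$.

*Generation in degree two.* Let $\alpha\in H^2(O,\mu_\ell^{\otimes n})$, $n\ge2$, be trivial at the real places. Choose $k$ so that $\alpha$ is locally trivial away from $v_1,\dots,v_k$. The class $y_k$ stays nontrivial at the places of $F'$ over these. Hence $L=F'(y_k^{1/\ell})$ splits $\alpha$. After trivializing $\mu_\ell$ over $F'$, we can write $\alpha=y_k\cup\beta$ with $\beta\in F'^\times$.

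At a prime of $O'$ that is inert in $L$, the valuation of $\beta$ is divisible by $\ell$, since $\alpha$ has invariant zero there. So the divisor of $\beta$ on $O'$ is the norm of a divisor on $O_L$. That divisor is principal by Lemma 6.3(1). After changing $\beta$ by a norm from $L$, we may assume $\beta\in O'^\times$. Averaging over $\mathrm{Gal}(F'/F)$ gives
$$\alpha\in y_k\cup H^1(O,\mu_\ell^{\otimes(n-1)}). \tag{6}$$

*Conclusion.* Let $\ell$ be odd. Then $D^i=0$ for $i\ge3$, and $D^2=Q\cdot D^1$ by (4) and (6). Apply Lemma 5.2 with $r=0$ and any complement $W$ of $Q$.

Let $\ell=2$. Then $F'=F$ and $D=H^*_{et}(O,\mathbf F_2)$. Let $\rho$ be the restriction to the $r$ real places. It is bijective in degrees $\ge3$ by Tate's theorem. By Lemma 6.3(1), the units of $O$ and of $O_L$ realize all combinations of signs. This provides the classes $\varepsilon_i$. Moreover, the real places split in $L$, so multiplying by the norm of a unit makes $\beta$ totally positive. Apply Lemma 5.2 with $W$ a complement of $Q$ in the space of totally positive classes. ∎

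**Theorem 6.5.** *Let $F$ be algebraic over a global field or over a finite field. Then*
$$c\colon\mathrm{fil}^\bullet_{ev}K(F)\to\mathrm{Fil}^\bullet_{mot}K(F)$$
*is an equivalence. Both sides agree with the even filtration of* [HRW]. *If $C$ is the profinite completion of $K(\bar F)$, where $\bar F$ is an algebraic closure, then*
$$\mathrm{Fil}^n_{mot}K(F)\simeq\mathrm{Tot}\,\tau_{\ge2n}\big(C^{\otimes_{K(F)}\,*+1}\big).$$

*Proof.* Condition (V) follows from (d), (e) and (f). Condition (K) passes to filtered unions of fields, and for finite fields it follows from (f) and (1). So let $F$ be a global field. We check (K) after localizing at each prime $\ell$.

If $\ell=\operatorname{char}F$, then $K^M_n(F)/\ell=0$ for $n\ge2$. By (e) and (f), $(A_n)_{(\ell)}=0$ for $n\ge2$, and (1) gives the claim. If $\ell\neq\operatorname{char}F$, then Lemma 5.1, Lemma 6.3 and Proposition 6.4 give the claim for each of the rings $O$, hence for their union $F$. By Theorem 4.5, $c$ is an equivalence.

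Now let $F$ be any field as in the statement, and let $C^\bullet$ be the completed motivic filtration on $C$. By (d) and (e), each $\bar A_n=\Sigma^{-2n}\mathrm{gr}^nC$ is a torsion-free group in degree $0$, and $\bar A_0=\hat{\mathbf Z}$. In particular $\pi_*C$ is even.

We claim that $\omega_kC^\bullet$ is a torsion-free group in degree $0$. It has a finite filtration with quotients $B_{k-j}\otimes\bar A_j$, so it is connective. By (f) and (1), its rationalization has no negative cohomology.

Modulo a prime $\ell\ne\operatorname{char}F$, its cohomology is computed by a spectral sequence from $\mathrm{Tor}^H(\mathbf F_\ell,\bar H)$. Here $H$ and $\bar H$ are the mod $\ell$ motivic cohomology rings of $F$ and $\bar F$. Both are free over $\mathbf F_\ell[\tau]$, so this is $\mathrm{Tor}^D(\mathbf F_\ell,\bar H/\tau)$. It vanishes for $t<s$, because $D$ is connected and $\bar H$ lies in cohomological degree $0$. For $\ell=\operatorname{char}F$ the same vanishing follows from (e). So no reduction modulo a prime has negative cohomology, and the claim follows.

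The group $\hat{\mathbf Z}/\mathbf Z$ is torsion-free as well. Thus Proposition 4.6 applies to the cofibre of $\mathrm{Fil}^\bullet_{mot}K(F)\to C^\bullet$, and the cofibre of $K(F)\to C$ is even flat. The remaining assertions follow from (c), since the motivic filtration is complete. ∎

**Corollary 6.6.** *Let $F$ and $E$ be fields as in Theorem 6.5. Every map of $E_1$-rings $K(F)\to K(E)$ lifts functorially to the motivic filtrations. It induces maps $\mathbf Z(n)(F)\to\mathbf Z(n)(E)$ and a map of motivic spectral sequences.*

*Proof.* Combine Theorem 6.5 with the functoriality in (b). ∎

### 6.2. Fields with finitely many power classes

For any field $F$, the $\ell$-completion of the motivic filtration is a weighted ring with $\Lambda=\mathbf Z_\ell$. It satisfies (V) by (d) and (e). So the comparison map for $K(F)^\wedge_\ell$ always exists.

**Theorem 6.7.** *Suppose that $F$ contains a primitive $\ell$-th root of unity and that $F^\times/\ell$ is finite. Then both even filtrations on $K(F)^\wedge_\ell$ agree with the $\ell$-completed motivic filtration.*

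*Proof.* The maximal pro-$\ell$ Galois group of $F$ is finitely generated. By [Ps2, Theorem 1.3] it is of elementary type. By [MPQT, Theorem A] the cohomology algebra of such a group is Koszul. In our case this algebra is $D=K^M_*(F)/\ell$.

Each $A_n/\ell$ has finite total cohomology, so the completed $A_n$ are perfect over $\mathbf Z_\ell$. By (1), so are the $B_n$. They are connective modulo $\ell$ by Lemma 5.1, hence connective by Nakayama's lemma. By Theorem 4.5, $c$ is an equivalence.

Let $C^\bullet$ be the $\ell$-completed motivic filtration on $K(\bar F)$. Each $\omega_kC^\bullet$ is perfect over $\mathbf Z_\ell$. Its reduction modulo $\ell$ lies in degree $0$, by the argument in the proof of Theorem 6.5. So it is a free module in degree $0$. Proposition 4.6, applied to the cofibre of the map to $C^\bullet$, and (c) give the comparison with [HRW]. ∎
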